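# Global weak solutions of the three-dimensional compressible Navier–Stokes equations for γ > 5/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isentropic compressible Navier–Stokes equations with constant viscosities have a global weak solution for every adiabatic exponent γ > 5/4 and all data of finite mass and energy. The result holds in every domain of ℝ³, with the no-slip condition, and on the torus. The Lions–Feireisl theory requires γ > 3/2, and a recent result on the torus requires γ > 4/3. The main step is a Morrey estimate for the density. We obtain it by integrating the equations along a well-chosen direction and testing the result with the gradient of a convex function of space and time.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a domain. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}S, \tag{1.1}
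$$

with $P=a\rho^\gamma$, $S=\mu(\nabla u+\nabla u^T)+\lambda(\operatorname{div}u)I$, and $u=0$ on $\partial\Omega$. Here $a,\mu>0$, $2\mu+3\lambda\ge0$ and $\gamma>1$. We write $m=\rho u$ and $\nu=2\mu+\lambda$. The data satisfy

$$
0\le\rho_0\in L^1\cap L^\gamma(\Omega),\qquad m_0=0\text{ on }\{\rho_0=0\},\qquad |m_0|^2/\rho_0\in L^1(\Omega). \tag{1.2}
$$

For $1<\ell<3$, let $D_0^{1,\ell}(\Omega)$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_\ell$, and put $D^{1,\ell}=D_0^{1,\ell}(\mathbb R^3)$. Functions on $\Omega$ are extended by zero. We write $Q=(0,T)\times\Omega$, and $C_w$ denotes weak continuity in time.

**Definition.** A *weak solution* on $(0,T)$ is a pair $\rho\ge0$, $u\in L^2(0,T;D^{1,2}_0(\Omega))$ with the following properties.

1. $\rho\in C_w([0,T];L^\gamma)$ and $m\in C_w([0,T];L^{2\gamma/(\gamma+1)})$, with initial values $\rho_0,m_0$, and $\int\rho(t)=\int\rho_0$.
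2. The momentum equation holds in $\mathcal D'(Q)$.
3. The continuity equation holds in $\mathcal D'((0,T)\times\mathbb R^3)$. So does its renormalized form
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u \tag{1.3}$$
for every $b\in C^1[0,\infty)$ that is constant for large arguments.
4. For almost every $t$,
$$\int\Big(\tfrac12\rho|u|^2+\tfrac a{\gamma-1}\rho^\gamma\Big)(t)+\int_0^t\!\!\int S:\nabla u\le\int\Big(\frac{|m_0|^2}{2\rho_0}+\tfrac a{\gamma-1}\rho_0^\gamma\Big).$$

A *global* weak solution is one that is a weak solution on $(0,T)$ for every $T<\infty$.

### Previous results

In three dimensions, Lions [12] proved existence for $\gamma\ge9/5$. Feireisl, Novotný and Petzeltová [8] reached $\gamma>3/2$. Below that value the energy no longer prevents concentration of $\rho u\otimes u$. Existence in this range, which contains air ($\gamma=7/5$), has been a central open problem of the theory. Hu [10] estimated the size of the possible concentration set.

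Smaller exponents are known for spherically symmetric flows (Jiang and Zhang [11]), and for planar flows and steady flows (Plotnikov and Weigant [17, 18]).

The best threshold I know for general three-dimensional data is that of Hong, Peng and Zhu [9], who obtain $\gamma>4/3$ on the torus. Liu and Zhang [13] construct weak solutions on $\mathbb R^3$ from fractional bounds on the momentum. I have seen only excerpts of these two preprints and cannot state the exact hypotheses of [13]. Neither is used below.

### New results

**Theorem 1.** *Let $\gamma>5/4$ and let $\Omega\subset\mathbb R^3$ be any domain, bounded or not. For all data satisfying (1.2) there is a global weak solution. The same holds on $\mathbb T^3$.*

In particular, this settles the existence problem for air in a container with no-slip walls. It also covers the physical exponents $4/3$ and $9/7$, which lie outside the range of [9]. The range $1<\gamma\le5/4$ is not settled here.

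Theorem 1 rests on an a priori estimate that needs no boundary condition. Call $(\rho,u,P)$ *admissible in $Q$ with bound $E$* if

- $\rho\ge0$, $P\ge a\rho^\gamma$ and $u\in L^2(0,T;D^{1,2})$;
- (1.1) holds in $\mathcal D'(Q)$;
- $\displaystyle\operatorname*{ess\,sup}_t\int_\Omega(\rho+\rho|u|^2+P)+\int_0^T\|\nabla u\|_2^2\,dt\le E.$

**Theorem 2.** *Let $\gamma>1$ and $0<\alpha<\alpha_*:=\dfrac{6\gamma-4}{2\gamma+1}$. Let $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$. For an admissible triple put*

$$H(t)=\sup_{x\in\mathbb R^3,\ r>0}\ r^{-\alpha}\int_{B_r(x)}(\chi\rho)(t,z)\,dz .$$

*Then $\int_0^TH^{\gamma+1/2}\,dt\le C$, where $C$ depends only on $E,T,\chi,\alpha,\gamma,a,\mu,\lambda$.*

The energy alone gives the Morrey exponent $3-3/\gamma$, which exceeds $1$ exactly when $\gamma>3/2$. We show that any exponent above $1$ suffices for compactness, and $\alpha_*>1$ exactly when $\gamma>5/4$.

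### The idea and its sources

The starting point is the identity that Neustupa and Yang [15], following Seregin and Šverák [19], use to study regularity of incompressible flows. Without magnetic field it reads

$$\int_{B_R(x_0)}\frac{2p+|u_{\rm tan}|^2}{|x-x_0|}\,dx=R^2\int_{|x-x_0|>R}\frac{2|u_{\rm rad}|^2-|u_{\rm tan}|^2}{|x-x_0|^3}\,dx .$$

The left integrand is $(u\otimes u+pI):D^2|x-x_0|$. Convexity of the cone $|x-x_0|$ gives the convective term a sign, so a lower bound on the pressure becomes a Morrey estimate.

In a gas the pressure is automatically nonnegative. However, the term $\partial_t(\rho u)$ forces an integration in time, and a fixed cone cannot follow a moving concentration. We therefore replace the cone by a convex function of space and time adapted to the solution. We construct it by optimal transport, as in Serre's compensated integrability for inviscid gases [20].

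The obstacle is then viscosity. The gradient of a Lipschitz convex function has, in general, just under half a derivative in $L^2$, while the viscous term requires a full one. The X-ray transform supplies the missing half derivative. This step is inspired by the use of the Radon transform for planar flows in [17].

Section 2 proves Theorem 2. Sections 3–6 adapt the Lions–Feireisl compactness method so that Theorem 2 replaces the assumption $\gamma>3/2$. Section 7 treats the torus.

## 2. Proof of the Morrey estimate

Points of $\mathbb R\times\mathbb R^2$ are written $(t,y)$, and $\operatorname{Div}$ is the row-wise divergence in $(t,y)$. For $G=0$ the next lemma is Serre's inequality [20].

**Lemma 3.** *Let $A,F,G$ be smooth and compactly supported on $\mathbb R\times\mathbb R^2$. Suppose that $A$ is a symmetric positive semidefinite $3\times3$ matrix field, that $G$ is a $2\times2$ matrix field supported in $\{|y|\le L\}$, and that*
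$$\operatorname{Div}A=F+(0,\operatorname{div}_yG).$$
*Then, for $0<\varepsilon<1/2$,*
$$\Big(\iint\sqrt{\det A}\Big)^{2/3}\le C_{L,\varepsilon}\Big(\|F\|_{L^1}+\int\|G(t)\|_{H^{1/2+\varepsilon}(\mathbb R^2)}\,dt\Big).$$

*Proof.* **Upper bound.** Let $\Phi$ be smooth and convex on $\mathbb R^3$, with $|\nabla\Phi|\le1$. Integration by parts gives

$$\iint A:D^2\Phi=-\iint F\cdot\nabla\Phi+\iint G:D_y^2\Phi .$$

Fix $0\le\zeta\in C_c^\infty(\mathbb R^2)$ equal to $1$ near $\{|y|\le L\}$. For fixed $t$ put $w=\zeta\nabla_y\Phi(t,\cdot)$. By convexity,

$$\int\zeta|D^2_y\Phi|\,dy\le\int\zeta\,\Delta_y\Phi\,dy\le\int|\nabla\zeta|\,dy.$$

Thus $\|w\|_\infty+\|w\|_{W^{1,1}}\le C$, and so $\|w(\cdot+h)-w\|_2^2\le C\min(|h|,1)$. Integrating against $|h|^{-3+2\varepsilon}dh$ gives $\|w\|_{H^{1/2-\varepsilon}}\le C$. Since $G:D_y^2\Phi=G:\nabla w$, we obtain

$$\iint A:D^2\Phi\le\|F\|_{L^1}+C\int\|G(t)\|_{H^{1/2+\varepsilon}}\,dt. \tag{2.1}$$

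By mollification, (2.1) holds for every convex $1$-Lipschitz $\Phi$. In that case $D^2\Phi$ is a positive semidefinite matrix-valued measure.

**Choice of $\Phi$.** Let $f=\sqrt{\det A}$ and $J=\iint f$. We may assume $J>0$. By Brenier's theorem [2], there is a convex $\Phi$ whose gradient pushes $J^{-1}f\,dt\,dy$ forward to the uniform probability measure on the unit ball $B_1\subset\mathbb R^3$. By McCann's theorem [14, Theorem 4.4], the density $D_a^2\Phi$ of the absolutely continuous part of $D^2\Phi$ satisfies

$$\det D^2_a\Phi=|B_1|f/J\quad\text{a.e. on }\{f>0\}.$$

Replace $\Phi$ by the supremum of its tangent affine functions at points of the open set $\{f>0\}$. This leaves $\Phi$ unchanged on that set and makes it $1$-Lipschitz on $\mathbb R^3$.

The singular part of $D^2\Phi$ is positive semidefinite. The arithmetic–geometric mean inequality therefore gives

$$\iint A:D^2\Phi\ge3\iint(\det A\,\det D_a^2\Phi)^{1/3}=3|B_1|^{1/3}J^{2/3}.$$

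Combine this with (2.1). ∎

For $\omega\in\mathbb S^2$ and $y\in\omega^\perp$, let $X_\omega g(y)=\int_{\mathbb R}g(y+\tau\omega)\,d\tau$. We recall the classical smoothing property of this transform.

**Lemma 4.** *If $g\in L^2(\mathbb R^3)$ is supported in $B_L$, then*
$$\int_{\mathbb S^2}\|X_\omega g\|^2_{H^{1/2}(\omega^\perp)}\,d\omega\le C_L\|g\|_2^2.$$

*Proof.* Cauchy–Schwarz gives $\|X_\omega g\|_2^2\le2L\|g\|_2^2$. The Fourier transform of $X_\omega g$ is the restriction of $\hat g$ to $\omega^\perp$. For $h\ge0$,

$$\int_{\mathbb S^2}\int_{\omega^\perp}|\xi|\,h(\xi)\,d\xi\,d\omega=2\pi\int_{\mathbb R^3}h,$$

because both sides define rotation-invariant measures that agree on radial functions. Take $h=|\hat g|^2$. ∎

**Proof of Theorem 2.**

*Step 1: localization.* The $4\times4$ matrix field

$$\mathcal A=\chi\begin{pmatrix}\rho&m^T\\ m&\rho u\otimes u+PI\end{pmatrix}=\chi\rho\,(1,u)\otimes(1,u)+\chi\operatorname{diag}(0,P,P,P)$$

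is integrable, compactly supported and positive semidefinite. By (1.1), on $\mathbb R\times\mathbb R^3$ we have

$$\operatorname{Div}_{t,x}\mathcal A=\mathcal F+(0,\operatorname{div}(\chi S)), \tag{2.2}$$

where

$$\mathcal F=\big(\rho\,\partial_t\chi+m\cdot\nabla\chi,\ \ m\,\partial_t\chi+(\rho u\otimes u+PI-S)\nabla\chi\big).$$

Admissibility gives $\|\mathcal F\|_{L^1}+\|\chi S\|_{L^2}\le C$.

*Step 2: projection.* Apply Lemma 4 to $\chi S(t)$ and integrate in $t$. This yields a direction $\omega$, independent of time, such that

$$\int_0^T\|X_\omega(\chi S)(t)\|_{H^{1/2}}^2\,dt\le C.$$

Rotate coordinates so that $\omega=e_3$, and write $X=X_{e_3}$ and $x=(x',x_3)$. Discard the last equation in (2.2) and integrate the other three in $x_3$. The $x_3$-derivatives disappear, leaving

$$\operatorname{Div}A=F+(0,\operatorname{div}_yG),\qquad\|F\|_{L^1}+\|G\|_{L^1_tH^{1/2}_y}\le C .$$

Here $A$ is the upper left $3\times3$ block of $X\mathcal A$, and $G$ is the upper left $2\times2$ block of $X(\chi S)$.

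*Step 3: the determinant.* Fix $0\le\kappa\in C_c^\infty(\mathbb R^2)$ with $\kappa\ge1$ on $\{|y|\le2\}$. For $0<r\le1$ put $\kappa_r=r^{-2}\kappa(\cdot/r)$ and

$$\sigma_r=\kappa_r*X(\chi\rho),\qquad\Pi_r=\kappa_r*X(\chi P).$$

Then $\kappa_r*A=A'+\operatorname{diag}(0,\Pi_r,\Pi_r)$, where $A'$ is positive semidefinite with upper left entry $\sigma_r$. Taking the Schur complement of that entry gives

$$\det(\kappa_r*A)\ge\sigma_r\Pi_r^2.$$

The same inequality holds if $A,\sigma_r,\Pi_r$ are also mollified in time. Moreover,
$$\|\kappa_r*G\|_{H^{1/2+\varepsilon}}\le Cr^{-\varepsilon}\|G\|_{H^{1/2}}.$$
Apply Lemma 3 to the fields mollified in both variables, and remove the time mollification by Fatou's lemma. We get

$$\iint\sigma_r^{1/2}\,\Pi_r\,dy\,dt\le C_\varepsilon r^{-3\varepsilon/2}. \tag{2.3}$$

*Step 4: the mass of a ball.* Fix $t$ and $x$, and let $M=\int_{B_r(x)}\chi\rho$. By Hölder's inequality,

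$$\int_{B_r(x)}\chi P\ge a\int_{B_r(x)}(\chi\rho)^\gamma\ge c\,r^{3-3\gamma}M^\gamma .$$

Hence $\sigma_r\ge r^{-2}M$ and $\Pi_r\ge c\,r^{1-3\gamma}M^\gamma$ on the disc $|y-x'|<r$. It follows that

$$\int\sigma_r^{1/2}\Pi_r\,dy\ge c\,r^{2-3\gamma}M^{\gamma+1/2}.$$

The left side does not depend on $x$, so we may take the supremum over $x$ before integrating in time. With $M(t,r)=\sup_x\int_{B_r(x)}\chi\rho$, estimate (2.3) gives

$$\int_0^TM(t,r)^{\gamma+1/2}\,dt\le C_\varepsilon r^{3\gamma-2-3\varepsilon/2}.$$

Finally, $H(t)\le E+2^\alpha\sup_{j\ge0}2^{j\alpha}M(t,2^{-j})$. Therefore

$$\int_0^TH^{\gamma+1/2}\,dt\le C+C_\varepsilon\sum_{j\ge0}2^{-j[3\gamma-2-\alpha(\gamma+1/2)-3\varepsilon/2]}.$$

Since $\alpha<\alpha_*$, the series converges for small $\varepsilon$. ∎

## 3. Trace inequalities

From now on $\gamma>5/4$. Fix $\alpha\in(1,\alpha_*)$. Then fix $q>\max(6,\gamma)$ so large that

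$$\vartheta:=\frac{\alpha-1}2-\frac3q>0,$$

and define

$$\frac1s=\frac12+\frac1q,\qquad Y=L^2(0,T;D^{1,s}).$$

A subscript $r\in(0,1]$ now denotes spatial convolution with a standard even mollifier $\eta_r$ supported in $B_r\subset\mathbb R^3$.

The next lemma is a subcritical form of Adams' trace inequality [1].

**Lemma 5.** *Let $f\ge0$ be supported in $B_L$, with $\int_{B_r(x)}f\le Hr^\alpha$ for all $x$ and all $r>0$. Write $\|w\|_f^2=\int f|w|^2$. For $w\in D^{1,s}$, $v\in D^{1,2}$, $Z\in L^q$ and $0<r\le1$,*

$$\|w\|_f+r^{-\vartheta}\|w-w_r\|_f\le CH^{1/2}\|\nabla w\|_s, \tag{3.1}$$

$$\|vZ_r-(vZ)_r\|_f\le CH^{1/2}r^\vartheta\|\nabla v\|_2\|Z\|_q. \tag{3.2}$$

*Proof.* For $\ell\in\{s,2\}$ and $w\in D^{1,\ell}$, put
$$N_r^\ell w(x)=r^{1-3/\ell}\|\nabla w\|_{L^\ell(B_r(x))}.$$
Since $\ell\le2$, Fubini's theorem gives

$$\|N_r^\ell w\|_f^2\le r^{2-6/\ell}\|\nabla w\|_\ell^{2-\ell}\int f(x)\int_{B_r(x)}|\nabla w|^\ell\,dz\,dx\le Hr^{2+\alpha-6/\ell}\|\nabla w\|_\ell^2 .$$

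Poincaré's inequality gives $|w_r-w_{r/2}|\le CN_r^\ell w$. Summing over the radii $2^{-j}r$, we find

$$\|w-w_r\|_f+\|N^\ell_rw\|_f\le CH^{1/2}r^{1+\alpha/2-3/\ell}\|\nabla w\|_\ell. \tag{3.3}$$

The exponent of $r$ is $\vartheta$ for $\ell=s$ and $\vartheta+3/q$ for $\ell=2$. Also $\|w_1\|_\infty\le C\|\nabla w\|_s$ by Sobolev's inequality, and $\int f\le L^\alpha H$. This proves (3.1).

For (3.2), write

$$\big(vZ_r-(vZ)_r\big)(x)=(v-v_r)(x)Z_r(x)+\int\eta_r(x-z)\,(v_r(x)-v(z))\,Z(z)\,dz.$$

By the Hölder and Poincaré inequalities, its modulus is at most
$$Cr^{-3/q}\|Z\|_q\,\big(|v-v_r|+N_r^2v\big)(x).$$
Now use (3.3) with $\ell=2$. ∎

Let $(\rho,u,P)$ be admissible and $\psi\in C_c^\infty(Q)$. Choose $\chi$ in Theorem 2 equal to $1$ on $\operatorname{supp}\psi$. Cauchy–Schwarz and the bounds on mass and kinetic energy give, for a.e. $t$,

$$\int|\psi|(\rho+|m|)|w|\,dx\le C\|w\|_{\chi\rho(t)}.$$

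By Theorem 2, $H^{1/2}$ is bounded in $L^2(0,T)$. Lemma 5 therefore yields

$$\iint|\psi|(\rho+|m|)\big(|w|+r^{-\vartheta}|w-w_r|\big)\le C\|w\|_Y, \tag{3.4}$$

$$\iint|\psi||m|\,|uZ_r-(uZ)_r|\le Cr^\vartheta\|Z\|_{L^\infty_tL^q_x}. \tag{3.5}$$

The constants depend on the triple only through $E$.

## 4. The pressure identity

Let $\mathcal K=\nabla\Delta^{-1}$ and $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^3$. We use the commutator theorem of Calderón and Coifman–Meyer [3, 4], as in [12, Chapter 5]:

$$\|\nabla(v\,\mathcal R_{ij}B-\mathcal R_{ij}(vB))\|_s\le C\|\nabla v\|_2\|B\|_q\qquad(v\in D^{1,2},\ B\in L^q). \tag{4.1}$$

The commutator also lies in $L^{3s/(3-s)}$, by the Hölder and Sobolev inequalities. It therefore belongs to $D^{1,s}$.

**Lemma 6.** *Let $(\rho,u,P)$ be admissible. Suppose that $b\in L^\infty(Q)$ and $h\in L^2(Q)$ satisfy $\partial_tb+\operatorname{div}(bu)=h$ in $\mathcal D'(Q)$. For $\psi\in C_c^\infty(Q)$ put*

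$$B=\psi b,\qquad g=\psi h+b(\partial_t\psi+u\cdot\nabla\psi),$$

$$W_i=\sum_j\big(u_j\mathcal R_{ij}B-\mathcal R_{ij}(u_jB)\big),\qquad F_\psi=m\,\partial_t\psi+(m\otimes u+PI-S)\nabla\psi .$$

*Then*

$$\|W+\mathcal Kg\|_Y\le C\big(\|B\|_{L^\infty_tL^q_x}+\|g\|_{L^2_tL^s_x}\big), \tag{4.2}$$

*and*

$$\iint\psi^2b\,(P-\nu\operatorname{div}u)=2\mu\iint u\cdot(BI-\mathcal RB)\nabla\psi-\iint\psi m\cdot(W+\mathcal Kg)-\iint F_\psi\cdot\mathcal KB. \tag{4.3}$$

*Proof.* Estimate (4.2) follows from (4.1) and the Calderón–Zygmund inequality.

Put $Z=\mathcal RB$. Since $\partial_tB+\operatorname{div}(Bu)=g$, we have

$$(\partial_t+u\cdot\nabla)\mathcal KB_r=(W+\mathcal Kg)_r+Z_ru-(Zu)_r .$$

The field $\psi\mathcal KB_r$ has compact support in $Q$ and belongs to $H^1_tH^k_x$ for every $k$. By density it may be used as a test function in the momentum equation. This gives

$$0=\iint F_\psi\cdot\mathcal KB_r+\iint\psi m\cdot\big[(W+\mathcal Kg)_r+Z_ru-(Zu)_r\big]+\iint\psi\,(PB_r-S:Z_r).$$

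Let $r\to0$. By (3.4) and (3.5), the middle integral tends to $\iint\psi m\cdot(W+\mathcal Kg)$. The other integrals converge because $B_r$ and $\mathcal KB_r$ converge boundedly almost everywhere, and $Z_r\to Z$ in $L^2$.

Finally, $\int\nabla(\psi u):\mathcal RB=\int B\operatorname{div}(\psi u)$ by Plancherel's theorem. Hence

$$\int\psi\,S:Z=\nu\int\psi B\operatorname{div}u+2\mu\int u\cdot(BI-Z)\nabla\psi ,$$

and (4.3) follows. ∎

## 5. Approximation and weak limits

### 5.1. Approximate solutions

Put $\beta=\gamma+4$. We use two standard results.

**(A) Existence with artificial pressure** ([8], [7, Theorem 1.1]; see also [16, Chapter 7]). On a smooth bounded domain, let $P=a\rho^\gamma+\delta\rho^\beta$ with $\delta>0$. For data satisfying (1.2) with $\rho_0\in L^\beta$, there is a weak solution on any finite time interval. The energy then contains the additional term $\delta\rho^\beta/(\beta-1)$. No condition $\gamma>3/2$ is needed: [7] requires only that $P\in C^1[0,\infty)$, $P(0)=0$ and $c^{-1}z^{\beta-1}-c\le P'(z)\le cz^{\beta-1}+c$, with $\beta>3/2$.

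**(B) The DiPerna–Lions lemma** [5]. Suppose that $0\le z\in L^2_{\rm loc}$, $u\in L^2_tH^1_{\rm loc}$, $h\in L^1_{\rm loc}$, and $\partial_tz+\operatorname{div}(zu)=h$. Then, for $b$ as in (1.3),

$$\partial_tb(z)+\operatorname{div}(b(z)u)=(b(z)-zb'(z))\operatorname{div}u+b'(z)h.$$

Exhaust $\Omega$ by an increasing sequence of smooth bounded domains $\Omega_n$. Set

$$\rho_{0,n}=\min(\rho_0,n)1_{\Omega_n},\qquad m_{0,n}=\frac{\rho_{0,n}}{\rho_0}\,m_0,\qquad\delta_n=n^{-\beta},$$

with $m_{0,n}=0$ where $\rho_0=0$. Since $\delta_n\int\rho_{0,n}^\beta\le n^{-1}\int\rho_0$, the initial energies converge to that of $(\rho_0,m_0)$. Let $(\rho_n,u_n)$ be the solution given by (A) on $(0,n)\times\Omega_n$, and let $P_n=a\rho_n^\gamma+\delta_n\rho_n^\beta$.

Fix $T<\infty$. We show that a subsequence converges to a weak solution on $(0,T)$. A diagonal argument in $T$ then gives a global solution. We pass to subsequences without relabelling.

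The triples $(\rho_n,u_n,P_n)$ are admissible in $(0,T)\times\Omega_n$ with a common bound. Thus, for any fixed cutoff in $C_c^\infty(Q)$, Sections 2–4 apply uniformly for large $n$.

The energy bounds, the equations and the Arzelà–Ascoli theorem give

$$\rho_n\to\rho\ \text{ in }C_w([0,T];L^\gamma),\qquad m_n\to m\ \text{ in }C_w([0,T];L^{2\gamma/(\gamma+1)}),$$

$$u_n\rightharpoonup u\ \text{ in }L^2(0,T;D_0^{1,2}(\Omega)).$$

The limits $\rho$ and $m$ have the required initial values.

Testing the continuity equation with a cutoff gives
$$\int_{|x|>2R}\rho_n(t)\le\int_{|x|>R}\rho_0+C/R.$$
So the limit conserves mass. Together with the $L^\gamma$ bound, this also shows that

$$\sup_n\iint_{Q\setminus K}(\rho_n+\rho)\to0\quad\text{as compact sets }K\text{ exhaust }Q. \tag{5.1}$$

### 5.2. The convective term

**Lemma 7.** *We have $m=\rho u$. If $w_n\rightharpoonup w$ in $Y$, then $\rho_nw_n\to\rho w$ and $m_nw_n\to mw$ in $\mathcal D'(Q)$.*

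*Proof.* Since $\rho_n(t)\rightharpoonup\rho(t)$ for every $t$, the functions of Theorem 2 satisfy $H\le\liminf H_n$. By Fatou's lemma, $\rho$ satisfies the conclusion of Theorem 2. Hence it satisfies the part of (3.4) involving $\rho$.

Let $\psi\in C_c^\infty(Q)$. By (3.4),

$$\iint\psi(\rho_nw_n-\rho w)=\iint\big((\psi\rho_n)_r\,w_n-(\psi\rho)_r\,w\big)+O(r^\vartheta),$$

uniformly in $n$. For fixed $r$, the functions $(\psi\rho_n)_r$ converge pointwise and boundedly to $(\psi\rho)_r$, and have a common compact support. Letting $n\to\infty$ and then $r\to0$ proves that $\rho_nw_n\to\rho w$.

Taking for $w_n$ a cutoff times $u_n$, we obtain $m=\rho u$. The kinetic energy

$$\int\frac{|m|^2}{2\rho}=\sup_{\phi\in C_c^\infty}\int\Big(m\cdot\phi-\frac12\rho|\phi|^2\Big)$$

is weakly lower semicontinuous, so $\rho|u|^2\in L^\infty_tL^1_x$. Thus all of (3.4) holds for the limit. The argument above now applies with $m_n$ in place of $\rho_n$. ∎

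In particular,

$$\rho_nu_n\otimes u_n\to\rho u\otimes u\quad\text{in }\mathcal D'(Q). \tag{5.2}$$

The continuity equation passes to the limit on $(0,T)\times\mathbb R^3$. The energy inequality follows by weak lower semicontinuity.

### 5.3. The pressure

Fix a smooth concave function $T_1$ with $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. For $k>0$ put $T_k(z)=kT_1(z/k)$. Then $0\le zT_k'(z)\le T_k(z)\le\min(z,2k)$.

Let $\theta=\gamma/q<1$, and apply Lemma 6 to the $n$-th solution with $b=(1+T_k(\rho_n))^\theta$. By (1.3), $|h|\le b\,|\operatorname{div}u_n|$. Also $b^q\le(1+\rho_n)^\gamma$. Consequently

$$\|B\|_{L^\infty_tL_x^q}+\|g\|_{L^2_tL_x^s}+\|\mathcal KB\|_{L^\infty}+\|F_\psi\|_{L^1}\le C,$$

uniformly in $n$ and $k$. By (3.4) and (4.2), the right side of (4.3) is bounded. So is $\iint\psi^2b\operatorname{div}u_n$. Letting $k\to\infty$, we get

$$\iint\psi^2P_n(1+\rho_n)^\theta\le C_\psi. \tag{5.3}$$

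Since $P_n\le C(1+\rho_n)^\beta$, the pressures are bounded in $L^{1+\theta/\beta}_{\rm loc}(Q)$. Splitting the integral at $\rho_n=N$ also gives

$$\iint\psi^2\delta_n\rho_n^\beta\le C\delta_nN^\beta+CN^{-\theta}.$$

Hence $\delta_n\rho_n^\beta\to0$ in $L^1_{\rm loc}(Q)$.

An overbar will denote a weak limit in $L^1_{\rm loc}$. We have shown that $P_n\rightharpoonup\overline P=a\overline{\rho^\gamma}$, and $\overline P\ge a\rho^\gamma$ by convexity. By (5.2), the triple $(\rho,u,\overline P)$ is admissible in $Q$.

It remains to prove (1.3) and the identity $\overline{\rho^\gamma}=\rho^\gamma$.

### 5.4. The effective viscous flux

To keep track of initial values, extend $(\rho_n,u_n)$ by $(\rho_{0,n},0)$ and $(\rho,u)$ by $(\rho_0,0)$ for $-1<t<0$. The continuity equations then hold on $(-1,T)\times\mathbb R^3$. By (B), so does (1.3) for $\rho_n$.

For $k\in\mathbb N$ put

$$h_{k,n}=(T_k(\rho_n)-\rho_nT_k'(\rho_n))\operatorname{div}u_n.$$

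Let $\overline{T_k}$, $\overline{T_k\operatorname{div}u}$ and $\overline{h_k}$ be the weak $L^2$ limits of $T_k(\rho_n)$, $T_k(\rho_n)\operatorname{div}u_n$ and $h_{k,n}$. By (1.3), $T_k(\rho_n)\to\overline{T_k}$ in $C_w([0,T];L^q)$.

We will use the following fact. If $z_n\to z$ in $C_w([0,T];L^q)$, then $z_n\to z$ strongly in $L^2_tH^{-1}_{\rm loc}$, and so

$$z_nu_n\to zu\quad\text{in distributions}. \tag{5.4}$$

In particular,

$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}\,u)=\overline{h_k}\quad\text{on }(-1,T)\times\mathbb R^3. \tag{5.5}$$

Apply Lemma 6 to $(\rho_n,u_n,P_n)$ with $b=T_k(\rho_n)$, and to $(\rho,u,\overline P)$ with $b=\overline{T_k}$. Each of the three terms on the right of (4.3) converges to its counterpart for the limit.

- **First term.** We have $B_n\to B$ and $\mathcal RB_n\to\mathcal RB$ in $C_w([0,T];L^q)$, so (5.4) applies.
- **Second term.** By (5.4), $B_nu_n\rightharpoonup Bu$ and $g_n\rightharpoonup g$ in $L^2$, and $(\mathcal RB_n)u_n\to(\mathcal RB)u$ in distributions. With (4.2), this gives $W_n+\mathcal Kg_n\rightharpoonup W+\mathcal Kg$ in $Y$. Now use Lemma 7.
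- **Third term.** Since $q>3$, the operator $\mathcal K:L^q(B_L)\to C(\overline{B_L})$ is compact. Thus $\mathcal KB_n$ converges uniformly on $\operatorname{supp}\psi$ to the continuous function $\mathcal KB$. The fields $F_{\psi,n}$ are bounded in $L^1$ and converge to $F_\psi$ in distributions, hence weakly as measures.

The left sides therefore converge as well. Since $\psi$ is arbitrary, we obtain Lions' effective flux identity

$$\nu D_k=a\big(\overline{\rho^\gamma T_k}-\overline{\rho^\gamma}\;\overline{T_k}\big)\quad\text{a.e. in }Q,\qquad D_k:=\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u. \tag{5.6}$$

## 6. Strong convergence of the density

This section follows Feireisl's argument [6, 8]. We give the details to show that it needs only $\gamma>1$ and works on any domain.

**Step 1: bounded oscillations.** For $y,z\ge0$,

$$|T_k(y)-T_k(z)|^{\gamma+1}\le(y^\gamma-z^\gamma)(T_k(y)-T_k(z)).$$

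With $y=\rho_n$ and $z=\rho$, the weak limit of the right side is

$$\big(\overline{\rho^\gamma T_k}-\overline{\rho^\gamma}\,\overline{T_k}\big)-\big(\overline{\rho^\gamma}-\rho^\gamma\big)\big(T_k(\rho)-\overline{T_k}\big).$$

Both factors of the last product are nonnegative, by convexity of $z^\gamma$ and concavity of $T_k$. Hence (5.6) gives, for every compact $K\subset Q$,

$$a\limsup_n\iint_K|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}\le\nu\iint_KD_k. \tag{6.1}$$

In particular $D_k\ge0$.

Let $d_k=\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}(Q)}$, which is finite. Weak lower semicontinuity of norms and interpolation between $L^1$ and $L^{\gamma+1}$ give

$$\iint_KD_k=\lim_n\iint_K(T_k(\rho_n)-\overline{T_k})\operatorname{div}u_n\le C\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^2(Q)}\le C(1+d_k).$$

The constant is independent of $K$ and $k$. The integrand on the left of (6.1) is at most $(2k)^\gamma(\rho_n+\rho)$. By (5.1), we may therefore let $K$ exhaust $Q$. This gives $d_k^{\gamma+1}\le C(1+d_k)$, so

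$$\sup_kd_k<\infty. \tag{6.2}$$

The $L^\gamma$ bound gives

$$\|\rho_n-T_k(\rho_n)\|_{L^1}+\|\rho-T_k(\rho)\|_{L^1}+\|\rho-\overline{T_k}\|_{L^1}\le Ck^{1-\gamma}. \tag{6.3}$$

Since $\|T_k(\rho)-\overline{T_k}\|_{L^{\gamma+1}(Q)}\le d_k$ and $\gamma+1>2$, interpolation yields

$$\|T_k(\rho)-\overline{T_k}\|_{L^2(Q)}\to0\quad\text{as }k\to\infty. \tag{6.4}$$

**Step 2: renormalization.** Let $b\in C^1[0,\infty)$ with $b'=0$ on $[N,\infty)$. Apply (B) to (5.5) and let $k\to\infty$. By (6.3), we obtain (1.3) on $(-1,T)\times\mathbb R^3$, provided that $b'(\overline{T_k})\overline{h_k}\to0$ in $L^1$.

To check this, note that on $\{\overline{T_k}\le N\}$,

$$|h_{k,n}|\le\big(N+|T_k(\rho_n)-\overline{T_k}|\big)\,1_{\{\rho_n\ge k\}}\,|\operatorname{div}u_n|.$$

The set $\{\rho_n\ge k\}$ has measure at most $C/k$. Hölder's inequality and weak lower semicontinuity give

$$\|b'(\overline{T_k})\overline{h_k}\|_{L^1}\le C_b\Big(Nk^{-1/2}+d_k\,k^{-\frac12+\frac1{\gamma+1}}\Big).$$

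This tends to $0$ by (6.2).

**Step 3: the oscillations vanish.** For $0<\epsilon<1\le k$ put

$$\Theta=T_k-T_\epsilon,\qquad\Lambda(z)=z\int_0^z\Theta(y)\,y^{-2}\,dy.$$

The function $\Theta$ is nondecreasing, vanishes near $0$, and is constant for large arguments. We have $z\Lambda'-\Lambda=\Theta$ and $\Lambda''=\Theta'/z$. Thus $\Lambda$ is convex, is affine for large $z$, and satisfies $0\le\Lambda(z)\le C_{k,\epsilon}z$.

By (1.3) and the continuity equation,

$$\partial_t\Lambda(\rho)+\operatorname{div}(\Lambda(\rho)u)+\Theta(\rho)\operatorname{div}u=0\quad\text{on }(-1,T)\times\mathbb R^3.$$

The functions $\Lambda(\rho)$, $\Lambda(\rho)u$ and $\Theta(\rho)\operatorname{div}u$ are integrable. Integrating once in space and twice in time gives

$$\iint_Q\Lambda(\rho)+\iint_Q(T-t)\,\Theta(\rho)\operatorname{div}u=T\int\Lambda(\rho_0).$$

The same identity holds for $\rho_n,u_n,\rho_{0,n}$. Moreover, $\int\Lambda(\rho_{0,n})\to\int\Lambda(\rho_0)$, and $\liminf\iint\Lambda(\rho_n)\ge\iint\Lambda(\rho)$ by convexity. Hence

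$$\limsup_n\iint_Q(T-t)\,\Theta(\rho_n)\operatorname{div}u_n\le\iint_Q(T-t)\,\Theta(\rho)\operatorname{div}u.$$

Since $T_\epsilon(z)^2\le2\epsilon z$, the terms containing $T_\epsilon$ are $O(\epsilon^{1/2})$ uniformly in $n$. Since $T_k(z)^2\le2kz$, (5.1) allows us to pass to the weak limit over all of $Q$ in the term containing $T_k$. Letting $\epsilon\to0$, we find

$$0\le\iint_Q(T-t)D_k\le\iint_Q(T-t)\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u .$$

By (6.4), the right side tends to $0$ as $k\to\infty$. Thus $\iint_KD_k\to0$ for every compact $K\subset Q$. Now (6.1) and (6.3) give

$$\limsup_n\|\rho_n-\rho\|_{L^1(K)}\le Ck^{1-\gamma}+C_K\Big(\iint_KD_k\Big)^{1/(\gamma+1)}\longrightarrow0\quad(k\to\infty).$$

Therefore $\rho_n\to\rho$ in $L^1_{\rm loc}(Q)$, and (5.3) gives $\overline P=a\rho^\gamma$. The pair $(\rho,u)$ is a weak solution. This proves Theorem 1 for domains in $\mathbb R^3$.

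## 7. The torus

Result (A) also holds with periodic boundary conditions, by the same construction (see also [12, Chapter 7]). Take $\Omega_n=\mathbb T^3$. We may assume $\int\rho_0>0$, since otherwise the zero solution works.

Conservation of mass and the $L^\gamma$ bound give $|\{\rho_n(t)\ge c\}|\ge c$ for some $c>0$ independent of $n$ and $t$. Poincaré's inequality then yields

$$\|u_n\|_{H^1}\le C\big(\|\nabla u_n\|_2+\|\sqrt{\rho_n}\,u_n\|_2\big).$$

So $u_n$ is bounded in $L^2_tH^1(\mathbb T^3)$. This space replaces $L^2_tD_0^{1,2}$ in the definition of a weak solution.

Lift the solutions periodically to $\mathbb R^3$. Multiply the velocities by a fixed cutoff equal to $1$ on a ball containing a closed period cell. The resulting triples are admissible in that ball. Hence the local conclusions of Lemma 7, (5.2), (5.3) and (5.6) hold on the torus. Section 6 applies unchanged, with spatial integrals over $\mathbb T^3$. This completes the proof of Theorem 1. ∎
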